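\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\bx}{\mathbf x}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Disks Maximize the Top Eigenvalue of Limiting Operators in the Plane}
\author{Claude}
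\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T_{F,S}=P_FB_SP_F$ be the operator on $L^2(\R^2)$ that limits a function to $F$ in space and to $S$ in frequency. We prove that if $S$ is a disk, then among all measurable sets $F$ of any given area, the top eigenvalue of $T_{F,S}$ is largest for disks and only for disks. This solves the planar case of the concentration problem of Donoho and Stark, whose one-dimensional case was recently settled by Abreu and Speckbacher. More generally, for every bounded $S$ we prove a sharp affine-invariant bound for the top eigenvalue, with equality only for a pair of polar ellipses. The proof restricts a band-limited function to the lines through its maximum, and solves the resulting extremal problem for entire functions by a reflection argument on a comb domain.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

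\section{Introduction}

\subsection{Background and SSLOs}
Let $F,S\subset\R^d$ have finite positive measure. Write $P_F$ for multiplication by $\mathbf 1_F$, write $B_S$ for the Fourier multiplier with symbol $\mathbf 1_S$, and let $PW_S$ be the range of $B_S$. The spatio--spectral limiting operator (SSLO) $T_{F,S}=P_FB_SP_F$ is compact and positive. Its top eigenvalue is the largest fraction of energy that a function with spectrum in $S$ can place in $F$:
\begin{equation}\label{rayleigh}
\lambda_1(T_{F,S})=\max_{0\ne\Phi\in PW_S}\frac{\int_F|\Phi|^2}{\int_{\R^d}|\Phi|^2}.
\end{equation}

For sets of fixed shape, the spectrum is now known in considerable detail. Slepian \cite{Sl} diagonalized the operator for two disks. Hughes, Israel and Mayeli \cite{HIM} used wave packets on the disk to bound the number of eigenvalues in $(\varepsilon,1-\varepsilon)$, and sharper and more general bounds followed in \cite{KL,Az}.

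In this paper the shape is the unknown: which set $F$ of a given measure maximizes \eqref{rayleigh}? Donoho and Stark \cite{DS1} conjectured that for $d=1$ and $S$ an interval, the answer is an interval. Abreu and Speckbacher \cite{AS} proved this in 2026. We answer the question for $d=2$.

\subsection{Main results}
Let $D(R)\subset\R^2$ be the disk of radius $R$ about the origin, let $D=D(1)$, and set
\[
\Lambda(R):=\lambda_1(T_{D(R),D}).
\]

\begin{theorem}\label{thm:disk}
Let $R>0$, and let $F\subset\R^2$ be measurable with $|F|=\pi R^2$. Then
\[
\lambda_1(T_{F,D})\le\Lambda(R).
\]
Equality holds if and only if $F$ is a disk, up to a null set.
\end{theorem}

This is a special case of an inequality for two sets. For $e_\alpha=(\cos\alpha,\sin\alpha)$ and a bounded set $S$ of positive measure, define
\[
\omega_S(\alpha):=\sup_{\xi,\xi'\in S}e_\alpha\cdot(\xi-\xi'),\qquad
S^*:=\{xe_\alpha:\ 0\le\alpha<\pi,\ |x|\le 2/\omega_S(\alpha)\}.
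\]
Thus $\omega_S$ is the width of $S$, and $S^*$ is the polar body of $\frac12(S-S)$. For a convex body symmetric about the origin, $S^*$ is the usual polar body.

\begin{theorem}\label{thm:general}
Let $F,S\subset\R^2$ be measurable sets of finite positive measure, with $S$ bounded. Then
\begin{equation}\label{bd:main}
\lambda_1(T_{F,S})\le\Lambda\Bigl(\sqrt{|F|/|S^*|}\Bigr).
\end{equation}
Equality holds when $S$ is an ellipse and $F$ is a translate of a dilate of $S^*$. Up to null sets, it holds in no other case.
\end{theorem}

Let $\bar\omega(S)=\frac1\pi\int_0^\pi\omega_S(\alpha)\,d\alpha$ be the mean width of $S$.

\begin{corollary}\label{cor:width}
With $F,S$ as above, put $\rho=\frac12\bar\omega(S)\sqrt{|F|/\pi}$. Then every $\Phi\in L^2(\R^2)$ satisfies
\begin{equation}\label{bd:jaming}
\|\Phi\|_2^2\le\frac1{1-\sqrt{\Lambda(\rho)}}\Bigl(\int_{\R^2\setminus F}|\Phi|^2+\int_{\R^2\setminus S}|\widehat\Phi|^2\Bigr).
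\end{equation}
The constant is optimal when $F$ and $S$ are disks.
\end{corollary}

All of these results follow from one inequality on the line. For $0<\tau<1$, define
\begin{equation}\label{def:Theta}
\Theta(t):=\min(t/\tau,1)-\min(t,1),\qquad t\ge0.
\end{equation}
This function equals $(1/\tau-1)t$ on $[0,\tau]$, equals $1-t$ on $[\tau,1]$, and vanishes for $t\ge1$.

\begin{theorem}\label{thm:line}
Let $R>0$ and $\tau=1-\Lambda(R)$. Let $G$ be an entire function of exponential type at most $2$, with $G\ge0$ on $\R$, $G(0)\ge1$ and $\int_\R G(x)|x|\,dx<\infty$. Then
\begin{equation}\label{bd:line}
\int_\R\Theta(G(x))\,|x|\,dx\ge R^2.
\end{equation}
Suppose that equality holds and $G\le1$ on $\R$. Then $G$ has only real zeros, $G''(0)<0$, and $\{x\in\R:G(x)>\tau\}=(-R,R)$. Moreover $G(x)=\varphi(x^2)^2$, where $\varphi$ is entire, $\varphi(0)=1$, and $\varphi(|\bx|^2)$ is a maximizer in \eqref{rayleigh} for the pair $(D(R),D)$.
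\end{theorem}

\subsection{Comparison of \eqref{bd:main} to previous results}
On the line, Donoho and Stark \cite{DS2} proved their conjecture for time--bandwidth products up to $0.8$. The general case is due to Abreu and Speckbacher \cite{AS}; see \cite{NRT,Ra,Ze} for related work on optimal sets and stability. The analogous theorem for the Gaussian short-time Fourier transform was proved by Nicola and Tilli \cite{NT}. To our knowledge, Theorem~\ref{thm:disk} is the first solution of the Fourier problem, for all values of the measure, in a dimension greater than one.

Jaming \cite{Ja}, extending work of Nazarov \cite{Na}, proved for connected $S$ an inequality of the form \eqref{bd:jaming} with constant $Ce^{C\rho}$ and unspecified $C$. Corollary~\ref{cor:width} gives the best possible function of $\rho$. Its size is known, since $1-\Lambda(\rho)\sim8\pi\rho e^{-2\rho}$ as $\rho\to\infty$ \cite{Sl}.

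As $F$ shrinks to a point, $\lambda_1(T_{F,S})\sim|F||S|/4\pi^2$, and \eqref{bd:main} becomes the Blaschke--Santal\'o inequality $|S||S^*|\le\pi^2$. Bianchi and Kelly \cite{BK} proved that inequality by Fourier analysis. In the plane, Theorem~\ref{thm:general} extends their bound on the value of a band-limited function at a point to its energy on a set of any area.

Two questions are not settled here. We do not treat dimensions $d\ge3$. We also do not decide whether a pair of disks is optimal when only the areas $|F|$ and $|S|$ are prescribed.

\subsection{Heuristic}
The following observation explains the choice of $\Theta$, and is not used in the proofs. A radial function $\varphi(|\bx|^2)$ has spectrum in $D$ when $\varphi(v)$ grows at most like $e^{\sqrt{|v|}}$. This condition is invariant under translations of $v$, and so is the area element $\pi\,dv$. Testing the eigenvalue equation for $(D(R),D)$ against $\varphi'$ therefore gives
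\[
\varphi(R^2)^2=(1-\Lambda(R))\,\varphi(0)^2 .
\]
So the same number $\tau$ is both the fraction of the energy lying outside the disk and the relative height of $\varphi^2$ on its boundary. As a result, the Lagrangian $\Theta$ of the problem is nonnegative and vanishes at the maximum level $t=1$. No line through the maximum can then gain from a long flat top, and one may hope to treat the lines separately. For $d\ge3$ and large $R$ the corresponding Lagrangian is negative near $t=1$, and this approach fails.

\subsection{Method and organization}
The proof of Theorem~\ref{thm:line} has three steps.
\begin{itemize}
\item[Step 1:] Relax the problem so that $G$ may be arbitrary between its outermost points of height $1$. A minimizer exists, and concavity forces it to be the square of a function $f$ with only real zeros.
\item[Step 2:] Use a second variation to show that the side lobes of $G$ on one half-line have height at most $\tau$.
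\item[Step 3:] Transfer the Euler--Lagrange equation to the comb domain onto which $\log f$ maps the upper half-plane. Comparison with the mirror image shows that $G$ is symmetric, and a symmetric minimizer yields a radial function in the plane.
\end{itemize}

Several ingredients have earlier sources. Restriction to lines through a point, followed by radial extension, is taken from Holt and Vaaler \cite{HV} and Bianchi and Kelly \cite{BK}. The comb representation is due to MacLane \cite{Ma}; see also \cite{EY}. The perturbation in Step~2 is the Loewner variation of one slit, and Step~3 is modeled on the reflection method of Alexandrov and Serrin \cite{Se}. The components of an optimal set on the line are studied through optimality conditions in \cite{AS,NRT}, but we do not use the results of those papers.

In \S\ref{sec:prelim} we state the relaxed problem. Step~1 is carried out in \S\ref{sec:min}, and Steps~2 and~3 in \S\ref{sec:sym}. The theorems are deduced in \S\ref{sec:proofs}. The appendices contain a growth estimate, the comb mapping, and a list of notation.

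\section{Definitions and notation}\label{sec:prelim}
Points of the plane are written $\bx$, and $\widehat\Phi(\xi)=\frac1{2\pi}\int\Phi(\bx)e^{-i\bx\cdot\xi}\,d\bx$. Complex numbers are written $z=x+iy$, and $\HH$ is the upper half-plane. \emph{Type $\sigma$} means entire of exponential type at most $\sigma$.

For bounded $S$, the functions in $PW_S$ are real-analytic and tend to $0$ at infinity. Hence \eqref{rayleigh} shows that $0<\Lambda<1$ and that $\Lambda$ is strictly increasing. Both sides of \eqref{bd:main} are unchanged if either set is translated, or if $(F,S)$ is replaced by $(AF,A^{-T}S)$ with $A$ an invertible matrix.

We use two classical facts; see \cite{Bo} and \cite[Chapter III, \S4]{SW}.
\begin{itemize}
\item[(E1)] Let $g\not\equiv0$ have type $\sigma$ and belong to $L^1(\R)$ or $L^2(\R)$. Then $g$ is bounded on $\R$ and $|g(z)|\le\|g\|_\infty e^{\sigma|y|}$. Also $g(z)\to0$ as $|x|\to\infty$, uniformly for bounded $y$, and $\int_\R(1+x^2)^{-1}\log|g(x)|\,dx>-\infty$.
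\item[(E2)] If $\Phi\in L^2(\R^2)$ extends to an entire function on $\C^2$ with $|\Phi(\mathbf z)|\le Ce^{|\mathbf z|}$, then $\Phi\in PW_D$.
\end{itemize}
Let $\cP$ be the space of functions $\psi$ of type $1$ with $\int_\R|\psi|^2(1+|x|)\,dx<\infty$. Each such function satisfies $\psi=\psi*k$ for a fixed Schwartz function $k$, so $\cP$ is closed under differentiation.

Throughout \S\S\ref{sec:prelim}--\ref{sec:sym}, we fix $\tau\in(0,1)$. The function $\Theta$ is $1/\tau$-Lipschitz, and it is concave on $[0,1]$.

\begin{definition}\label{def:class}
Let $G$ have type $2$, be real on $\R$, and satisfy $\int_\R|G||x|\,dx<\infty$. Let $I_G$ be the convex hull of the compact set $\{x\in\R:G(x)\ge1\}$. We write $G\in\cA$ if $0\in I_G$ and $G\ge0$ on $\R\setminus I_G$. For such $G$, put
\[
J(G):=\int_{\R\setminus I_G}\Theta(G(x))\,|x|\,dx,\qquad
M(G):=\int_{\R\setminus I_G}\sgn(x)\,\Theta(G(x))\,dx.
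\]
\end{definition}

No sign condition is imposed inside $I_G$. The class $\cA$ contains $(2\sin(x/2)/x)^4$, so it is nonempty. The reflection $x\mapsto-x$ preserves $\cA$ and $J$. If $G\in\cA$ and $t\in I_G$, then $G(\cdot+t)\in\cA$ and
\begin{equation}\label{translate}
J(G(\cdot+t))=J(G)-tM(G).
\end{equation}
Thus a translation and a reflection bring any $G\in\cA$ to the position $I_G=[0,\ell]$, with $\ell\ge0$, without increasing $J$.

\section{A minimization problem on the line}\label{sec:min}

\subsection{Existence of a minimizer}
\begin{proposition}\label{prop:exist}
The functional $J$ attains its infimum on $\cA$.
\end{proposition}

\begin{proof}
Take a minimizing sequence $G_n$ with $I_{G_n}=[0,\ell_n]$. By Lemma~\ref{lem:growth},
\begin{equation}\label{growth}
|G_n(z)|\le\exp\bigl(2\,|\Im\sqrt{z(z-\ell_n)}|\bigr),\qquad z\in\C.
\end{equation}
We first show that there is a constant $C$, independent of $n$, such that
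\begin{equation}\label{tight}
G_n(x)<\tau\qquad\text{if }|x|\ge\ell_n\text{ and }x(x-\ell_n)\ge C.
\end{equation}
Parametrize either half-line by $x(s)=\ell_n/2\pm\sqrt{s^2+\ell_n^2/4}$, so that $x(x-\ell_n)=s^2$. The function $G_n(x(s))$ is analytic for $\Re s>0$, and \eqref{growth} bounds it by $e^{2|\Im s|}$. By Cauchy's estimate, its derivative is at most $e^2$ in modulus for real $s\ge1$.

Suppose that $G_n\ge\tau$ at a point with $|x|\ge\ell_n$ and parameter $s\ge1$. Since $G_n\to0$ at infinity, $G_n(x(s_1))=\tau$ for some $s_1\ge s$. Then $\Theta(G_n(x(\cdot)))\ge(1-\tau)/2$ on an interval $[s_1,s_1+\delta]$, with $\delta>0$ depending only on $\tau$. On this interval $|x|\,|dx|\ge\frac13|2x-\ell_n|\,|dx|=\frac23s\,ds$. Hence $J(G_n)\ge\frac13(1-\tau)\delta s_1$, which proves \eqref{tight}.

Passing to a subsequence, we have two cases.

\emph{Case 1: $\ell_n\to\ell<\infty$.} By \eqref{growth} and Montel's theorem, we may assume that $G_n\to G$ locally uniformly. The limit has type $2$, equals $1$ at $0$ and at $\ell$, and satisfies $0\le G\le1$ off $[0,\ell]$. Fatou's lemma gives $\int_{\R\setminus[0,\ell]}\Theta(G)|x|\,dx\le\inf J$. By \eqref{tight}, $\Theta(G)=(1/\tau-1)G$ for large $|x|$, so $\int|G||x|\,dx<\infty$. Hence $G\in\cA$ and $I_G\supset[0,\ell]$, and $G$ is a minimizer.

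\emph{Case 2: $\ell_n\to\infty$.} Put $H_n(v)=G_n(\ell_n+v/\ell_n)$. By \eqref{growth}, we may assume that $H_n\to H$ locally uniformly, where $|H(v)|\le e^{2\sqrt{|v|}}$. We have $H(0)=1$ and $0\le H\le1$ on $[0,\infty)$. By \eqref{tight}, $H(v)\le\tau$ for $v\ge C$. Since $J(G_n)\ge\int_0^\infty\Theta(H_n(v))\,dv$, the function $G(x)=H(x^2)$ satisfies
\[
\int_\R\Theta(G)|x|\,dx=\int_0^\infty\Theta(H(v))\,dv\le\inf J .
\]
As in Case~1, $G$ belongs to $\cA$ and is a minimizer.
\end{proof}

\subsection{Zeros of a minimizer}
From now on, $G$ is an arbitrary minimizer, placed so that $I:=I_G=[0,\ell]$. Write $M=M(G)$, and define
\[
E:=\{x\in\R\setminus I:\ \tau<G(x)<1\},\qquad E_+:=E\cap(0,\infty),\qquad E_-:=E\cap(-\infty,0).
\]
The set $E$ is a finite union of bounded intervals. If $\ell=0$, we reflect $G$ if necessary so that $|E_-|\ge|E_+|$.

\begin{lemma}\label{lem:zeros}
All zeros of $G$ are real and lie outside $I$.
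\end{lemma}

\begin{proof}
The number of zeros in $I$, with multiplicity, is even because $G(0)=G(\ell)=1$. So if the lemma fails, there is a real quadratic polynomial $q$ such that $G/q$ is entire and $q>0$ on $\R\setminus(0,\ell)$. Put $g(x)=x(x-\ell)G(x)/q(x)$. Then $0\le g\le CG$ on $\R\setminus I$. For small $|\epsilon|$, the function $G+\epsilon g$ lies in $\cA$ and equals $1$ at $0$ and $\ell$. Hence
\[
j(\epsilon):=\int_{\R\setminus I}\Theta(G+\epsilon g)|x|\,dx\ge J(G+\epsilon g)\ge J(G)=j(0).
\]
By dominated convergence, $j$ is differentiable at $0$. Therefore $\int_{\R\setminus I}\Theta'(G)g|x|\,dx=0$.

Now take $\epsilon<0$ small. Then $0\le G+\epsilon g\le G<1$ off $I$, so concavity gives
\[
\Theta(G+\epsilon g)\le\Theta(G)+\epsilon\Theta'(G)g
\]
almost everywhere there. The inequality is strict on the nonempty open set where $G+\epsilon g<\tau<G$. Thus $j(\epsilon)<j(0)$, a contradiction.
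\end{proof}

It follows that $G=f^2$, where $f\in\cP$ is real on $\R$ and $f(0)=1$. List the zeros $z_k$ of $f$ with multiplicity. Hadamard's factorization gives
\begin{equation}\label{hadamard}
f(z)=e^{bz/2}\prod_k\Bigl(1-\frac z{z_k}\Bigr)e^{z/z_k},\qquad b:=G'(0),\qquad\kappa:=-\Bigl(\frac{G'}G\Bigr)'(0)=2\sum_k\frac1{z_k^2}.
\end{equation}
Call the components of $\R\setminus\{f=0\}$ \emph{lobes}. The \emph{central lobe} is the one containing $I$. By \eqref{hadamard}, $\log|f|$ is concave on each lobe. An unbounded lobe would force exponential decay of $f$ on a half-line, contrary to (E1). So $f$ has infinitely many zeros of each sign, and we obtain the following properties.
\begin{itemize}
\item[(L1)] On each lobe, $(\log|f|)''<0$, and $f$ has exactly one critical point.
\item[(L2)] $I=\{x\in\R:G(x)\ge1\}$. If $\ell>0$, then $b>0$ and $G>1$ on $(0,\ell)$. If $\ell=0$, then $b=0$ and $G''(0)<0$.
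\item[(L3)] For each $x$, the function $|f(x+iy)|$ is strictly increasing in $y\ge0$.
\end{itemize}

\subsection{The Euler--Lagrange equation}
Put $\eta(x):=\sgn(x)\,\Theta'(G(x))$. This is a step function with finitely many jumps. Almost everywhere,
\begin{equation}\label{eta}
\eta G'=\bigl(\sgn(x)\Theta(G)\bigr)',\qquad \eta G=\sgn(x)\bigl(\Theta(G)-\mathbf 1_E\bigr).
\end{equation}
The function $\sgn(x)\Theta(G)$ is Lipschitz, because $\Theta(G(0))=0$.

If $\psi\in\cP$ is real on $\R$ and $\psi(0)=0$, then $G_\epsilon=(f+\epsilon\psi)^2$ belongs to $\cA$. Hence
\begin{equation}\label{compete}
\int_\R\Theta(G_\epsilon)|x|\,dx\ge J(G_\epsilon)\ge J(G)=\int_\R\Theta(G)|x|\,dx .
\end{equation}
Differentiating at $\epsilon=0$ by dominated convergence, and then taking complex linear combinations, we get
\begin{equation}\label{EL}
\int_\R x\,\eta f\psi\,dx=0\qquad\text{for all }\psi\in\cP\text{ with }\psi(0)=0.
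\end{equation}

Define the constants
\begin{equation}\label{def:c}
c:=\int_\R x\,\eta G\,dx=J(G)-\int_E|x|\,dx,\qquad\gamma:=|E_-|-|E_+|.
\end{equation}
For $z\in\HH$, define
\begin{align}
\cU(z)&:=\int_\R\frac{\sgn(t)\Theta(G(t))}{t-z}\,dt+\frac Mz=\frac1z\int_\R\frac{|t|\,\Theta(G(t))}{t-z}\,dt,\label{def:U}\\
\cW(z)&:=\int_E\frac{\sgn(t)}{t-z}\,dt-\frac\gamma z-\frac c{z^2},\label{def:W}
\end{align}
and $\cK:=\cU-\cW$. The derivative $\cW'$ is a rational function, real on $\R$, whose poles lie in $\partial E$.

\begin{lemma}\label{lem:ode}
In $\HH$ we have
\begin{equation}\label{ode}
\cU'=\frac{G'}G\,\cK,\qquad\text{equivalently}\qquad\Bigl(\frac\cK G\Bigr)'=-\frac{\cW'}G .
\end{equation}
Moreover $M=-bc$ and $b\gamma=c(b^2+\kappa)$.
\end{lemma}

\begin{proof}
Let
\[
N(t,z):=\frac1{t-z}+\frac1z+\frac t{z^2}=\frac{t^2}{z^2(t-z)}.
\]
The second identity in \eqref{eta} gives the first formula below. Since $\cU'(z)=-\int\sgn(t)\Theta(G)\,\partial_tN\,dt$, an integration by parts gives the second:
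\begin{equation}\label{K}
\cK(z)=\int_\R\eta(t)G(t)N(t,z)\,dt,\qquad\cU'(z)=\int_\R\eta(t)G'(t)N(t,z)\,dt .
\end{equation}
Apply \eqref{EL} to $\psi(t)=t\,\bigl(f(t)f'(z)-f'(t)f(z)\bigr)/(t-z)$. The result is $f'(z)\cK(z)=\frac12f(z)\cU'(z)$, which is \eqref{ode}.

Now let $z=iy\to0$. We have $z^2N=t+zt/(t-z)$, and $t/(t-z)\to1$ boundedly. By \eqref{eta},
\[
\int t\,\eta G'\,dt=-M,\qquad\int\eta G'\,dt=0,\qquad\int\eta G\,dt=M+\gamma.
\]
Multiplying \eqref{ode} by $z^2$, we therefore obtain
\[
-M+o(z)=\bigl(b-\kappa z+o(z)\bigr)\bigl(c+(M+\gamma)z+o(z)\bigr).
\]
Hence $M=-bc$ and $b(M+\gamma)=\kappa c$.
\end{proof}

\begin{lemma}\label{lem:signs}
We have $M\le0$, $c\ge0$ and $\gamma\ge0$, and $c=0$ if $M=0$. There is a number $\varrho\ge0$ with the following properties.
\begin{itemize}
\item[(a)] $\gamma|z|\ge2c$ for $|z|\ge\varrho$.
\item[(b)] On the disk $|z|\le\varrho$, the function $f$ has no zeros and $|\log f|\le2$, where $\log f(0)=0$.
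\end{itemize}
\end{lemma}

\begin{proof}
If $\ell=0$, then $b=0$, so Lemma~\ref{lem:ode} gives $M=c=0$. In this case $\gamma\ge0$ by our normalization. If $\ell>0$, then $M\le0$ by \eqref{translate} and minimality. Since $b>0$, the remaining sign assertions follow from Lemma~\ref{lem:ode}.

If $c=0$, take $\varrho=0$. Otherwise take $\varrho=2c/\gamma=2b/(b^2+\kappa)$, so that (a) holds. Then $b\varrho\le2$ and $\kappa\varrho^2\le1$. Hence $\sum_k|z/z_k|^2\le\frac12$ for $|z|\le\varrho$. Now (b) follows from \eqref{hadamard} and the bound $|\log(1-s)+s|\le2|s|^2$ for $|s|\le1/\sqrt2$.
\end{proof}

Put $U=\frac1\pi\Im\cU$ and $W=\frac1\pi\Im\cW$, and let $\Pi[\,\cdot\,]$ denote the Poisson integral in $\HH$. From \eqref{def:U} and \eqref{def:W},
\begin{align}
U(z)&=\Pi[\sgn\cdot\,\Theta(G)](z)+\frac{|M|\,y}{\pi|z|^2},\label{U}\\
W(z)&=\Pi[\sgn\cdot\,\mathbf 1_E](z)+\frac y{\pi|z|^2}\Bigl(\gamma+\frac{2cx}{|z|^2}\Bigr)\label{W1}\\
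&=\frac y{\pi|z|^2}\Bigl(\int_E|t|\,\frac{2x-t}{|z-t|^2}\,dt+\frac{2cx}{|z|^2}\Bigr).\label{W2}
\end{align}

\section{Second variation and symmetry of minimizers}\label{sec:sym}
The goal of this section is the following description of the minimizer $G=f^2$.

\begin{proposition}\label{prop:sym}
There is an entire function $\varphi$, with $\varphi(0)=1$ and $|\varphi(v)|\le e^{\sqrt{|v|}}$, such that $f(z)=\varphi(z(z-\ell))$. With $v_0:=J(G)$,
\begin{equation}\label{profile}
\{v\ge0:\varphi(v)^2>\tau\}=[0,v_0),\qquad\int_{v_0}^\infty\varphi^2\,dv=\tau\int_0^\infty\varphi^2\,dv<\infty .
\end{equation}
\end{proposition}

\subsection{The negative half-line}
Let $x_*\ne0$ be a real point at which $\eta$ does not jump. Let $\Gamma$ be the real axis with a small semicircular detour below $x_*$, and extend $\eta$ to the detour as a constant. Moving the first integral in \eqref{K} to $\Gamma$ continues $\cK$ analytically to a neighborhood of $x_*$. The identity $\cK'+\cW'=(G'/G)\cK$ persists there, and
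\begin{equation}\label{Kprime}
\cK'(x_*)=\int_\Gamma\eta G\,r\,dt,\qquad r(t):=\frac1{(t-x_*)^2}-\frac1{x_*^2}-\frac{2t}{x_*^3}.
\end{equation}
Note that $r(t)=O(t^2)$ at the origin and $r(t)=O(|t|)$ at infinity.

\begin{lemma}\label{lem:low}
On every lobe to the left of the central lobe, $G\le\tau$.
\end{lemma}

\begin{proof}
Suppose that the critical point $x_*$ of such a lobe satisfies $G(x_*)>\tau$. Then $x_*$ is an interior point of $E_-$, and $|x_*|>\varrho$ by Lemma~\ref{lem:signs}(b). Since $\int_\R(t-z)^{-2}dt=0$ for $z\in\HH$, formula \eqref{def:W} and Lemma~\ref{lem:signs}(a) give
\begin{equation}\label{Wpos}
\cW'(x_*)=\int_{E_+}\frac{dt}{(t-x_*)^2}+\int_{\R\setminus E_-}\frac{dt}{(t-x_*)^2}+\frac{\gamma-2c/|x_*|}{x_*^2}>0 .
\end{equation}

Put $\mu(x)=x/(x-x_*)$. Then $\mu f'\in\cP$, and this function vanishes at $0$. We expand the left side of \eqref{compete} for
\[
G_\epsilon=(f+\epsilon\mu f')^2=G+\epsilon\mu G'+\epsilon^2\mu^2f'^2 .
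\]
Since $\Theta(t)=(1/\tau-1)t-\tau^{-1}(t-\tau)_++(t-1)_+$, we have almost everywhere
\[
\Theta(G_\epsilon)-\Theta(G)=\Theta'(G)(G_\epsilon-G)-\tau^{-1}d_\tau+d_1 .
\]
Here $d_t=|G_\epsilon-t|$ where $G_\epsilon-t$ and $G-t$ have opposite signs, and $d_t=0$ elsewhere. As $\epsilon\to0$, the support of $d_t$ shrinks to the finite set $\{G=t\}$.

If $G(p)=t$ and $G'(p)\ne0$, the root of $G_\epsilon-t$ near $p$ is $p-\epsilon\mu(p)+O(\epsilon^2)$. So this point contributes
\[
\tfrac12\epsilon^2\,|p|\,\mu(p)^2\,|G'(p)|+O(|\epsilon|^3)
\]
to $\int d_t|x|\,dx$. Points with $G(p)=\tau$ and $G'(p)=0$ may be ignored in an upper bound, since $d_\tau\ge0$. The level $1$ is tangential only when $\ell=0$. In that case $G_\epsilon-G=O(|\epsilon|x^2)$ near $0$, so $d_1=0$ for small $\epsilon$ by (L2).

Write $[\eta]_p=\eta(p+)-\eta(p-)$. The first-order term vanishes by \eqref{EL}, so \eqref{compete} implies
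\[
0\le Q:=\int_\R x\,\eta\,\mu^2f'^2\,dx+\sum_p[\eta]_p\,\bigl(x\mu^2ff'\bigr)(p).
\]
The sum equals $-\int_\Gamma\eta\,(x\mu^2ff')'\,dx$. Therefore
\[
Q=-\int_\Gamma\eta f\,\bigl(x\mu^2f'\bigr)'\,dx .
\]

The function $x\mu^2f'$ has a simple pole at $x_*$, with residue $x_*^3f''(x_*)$. Put $\beta=x_*^3f''(x_*)/f(x_*)$. Then $\beta>0$, by (L1) and because $x_*<0$. Since $f'(x_*)=0$, the function
\[
\psi(x):=\frac{(x\mu^2f')'+\beta fr}{x}
\]
is entire, and it vanishes at $0$. It belongs to $\cP$, because $|\psi|\le C(|f|+|f'|+|f''|)$ for large $|x|$. Applying \eqref{EL} and \eqref{Kprime}, we find
\[
Q=\beta\int_\Gamma\eta Gr\,dx=\beta\,\cK'(x_*)=-\beta\,\cW'(x_*).
\]
The last equality uses $G'(x_*)=0$. By \eqref{Wpos}, $Q<0$, a contradiction.
\end{proof}

Consequently $E_-=(-a,0)$ for some $a>0$ with $G(-a)=\tau$, and $\eta$ has no jumps on $(-\infty,-a)$. Since $E\subset(-a,\infty)$ and $c\ge0$, formula \eqref{W2} and its normal derivative on $\R$ give
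\begin{equation}\label{Wneg}
W(x+iy)<0\quad\text{and}\quad\cW'(x)=\pi\,\partial_yW(x)<0\qquad\text{for }x<-a,\ y>0 .
\end{equation}

\begin{lemma}\label{lem:simple}
The negative zeros of $f$ are simple.
\end{lemma}

\begin{proof}
Let $x_*<0$ be a multiple zero, so that $x_*<-a$. Then $\psi=fr/x$ is admissible in \eqref{EL}, and $\cK'(x_*)=0$ by \eqref{Kprime}. In the identity $\cK'+\cW'=(G'/G)\cK$, the left side is regular at $x_*$, while $G'/G$ has a simple pole. Hence $\cK(x_*)=0$ as well, and the right side vanishes at $x_*$. Thus $\cW'(x_*)=0$, contrary to \eqref{Wneg}.
\end{proof}

\subsection{Transfer to the comb domain}
Let $\theta=\log f$ on $\overline\HH\setminus\{f=0\}$, with $\theta(0)=0$. We write $\zeta=h+i\phi$ for points of the $\theta$-plane. On each lobe, $\Im\theta$ is a constant multiple $k\pi$ of $\pi$. We have $k=0$ on the central lobe, $k>0$ to its left, and $k<0$ to its right. The image of this lobe is the slit
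\[
L_k=\{h+ik\pi:\ h\le h_k\},
\]
where $h_k$ is the maximum of $\log|f|$ on the lobe. The increasing half of the lobe corresponds to the upper side of the slit, and the decreasing half to the lower side. If a value of $k$ is skipped because of a multiple zero, we put $h_k=-\infty$ and $L_k=\varnothing$.

Set $h_\tau=\frac12\log\tau$. By (L2) and Lemmas~\ref{lem:low} and~\ref{lem:simple},
\[
h_0\ge0,\qquad-\infty<h_k\le h_\tau\quad\text{and}\quad h_{-k}<0\qquad(k\ge1).
\]
By Lemma~\ref{lem:comb}, $\theta$ maps $\HH$ conformally onto $\Omega=\C\setminus\bigcup_kL_k$, and $\theta(z)\to\infty$ as $z\to\infty$. Define
\[
u:=U\circ\theta^{-1},\qquad w:=W\circ\theta^{-1},\qquad\vartheta(h):=\Theta(e^{2h}).
\]
By \eqref{U}, $U$ is continuous on $\overline\HH\setminus\{0\}$, and it vanishes at the zeros of $f$ and at infinity. Hence $u$ extends continuously to $\C\setminus L_0$, it tends to $0$ as $\zeta\to\infty$, and
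\[
u=-\vartheta(h)\ \text{ on }L_k,\qquad u=\vartheta(h)\ \text{ on }L_{-k}\qquad(k\ge1).
\]
Equation \eqref{ode} says that $d\cU/d\theta=2\cK$. Thus in $\Omega$,
\begin{equation}\label{uder}
\partial_hu=2(u-w),\qquad\partial_\phi u=\frac2\pi\Re\cK\circ\theta^{-1}.
\end{equation}

\begin{lemma}\label{lem:left}
Let $k\ge1$.
\begin{itemize}
\item[(a)] The function $u$ is superharmonic near each point of $L_k$. It is not harmonic near any point $h+ik\pi$ with $h<h_k$.
\item[(b)] If $h_k<h\le h_\tau$, then $u(h+ik\pi)>-\vartheta(h)$.
\item[(c)] If $h>h_k$, then $w(h+ik\pi)>-1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $h<h_k$, and let $x'<x''$ be the points of the $k$th lobe where $G=e^{2h}$. Since $\cK$ continues analytically across this lobe, $u$ is smooth up to each side of the slit near $h+ik\pi$. By \eqref{uder}, \eqref{ode} and \eqref{Wneg}, the jump of $\partial_\phi u$ from the lower side to the upper side is
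\[
\frac2\pi e^{2h}\Re\Bigl(\frac\cK G(x')-\frac\cK G(x'')\Bigr)=\frac2\pi e^{2h}\int_{x'}^{x''}\frac{\cW'}G\,dx<0 .
\]
So $\Delta u$ is a strictly negative measure on the open slit. The tip is a removable point, since $u$ is continuous there.

(b) The preimage of the segment $\{h+ik\pi:h_k<h\le h_\tau\}$ is a curve in $\HH$ starting at a point of $(-\infty,-a)$. On this curve $|G|\le\tau$. By (L3), $|G(-a+iy)|>\tau$ for $y>0$, so the curve stays in $\{x<-a\}$. Hence $w<0$ on the segment, by \eqref{Wneg}. By \eqref{uder}, $e^{-2h}u$ is then strictly increasing along the segment. Its initial value is $-(1/\tau-1)$, which proves (b).

(c) The preimage $z$ of the point satisfies $|\theta(z)|\ge\pi$. So $|z|>\varrho$, by Lemma~\ref{lem:signs}(b). By Lemma~\ref{lem:signs}(a), the second term in \eqref{W1} is nonnegative at $z$. The first term exceeds $-1$.
\end{proof}

\subsection{Reflection}
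\begin{lemma}\label{lem:reflect}
For every $k\ge1$, we have $h_{-k}=h_k$.
\end{lemma}

\begin{proof}
Define $Z(\zeta)=u(\zeta)+u(\bar\zeta)$ on $\C\setminus L_0$. This function is continuous, is symmetric about the real axis, and tends to $0$ at infinity.

\emph{Behavior at the central slit.} Let $\zeta$ approach a point $h\in L_0$. Then $\theta^{-1}(\zeta)$ and $\theta^{-1}(\bar\zeta)$ approach the two points of the central lobe where $G=e^{2h}$; these points coincide if $h=h_0$. The values of $\sgn(x)\Theta(G)$ at the two points are $\pm\vartheta(h)$. The last term in \eqref{U} is nonnegative. Hence $\liminf Z\ge0$ at every point of $L_0$.

\emph{Behavior on the mirror image of $L_{-k}$.} Let $k\ge1$ and $\zeta=h+ik\pi$ with $h\le h_{-k}$. Then $Z(\zeta)=u(\zeta)+\vartheta(h)$, and there are three cases.
\begin{itemize}
\item[(i)] If $h\le h_k$, then $Z(\zeta)=0$.
\item[(ii)] If $h_k<h\le h_\tau$, then $Z(\zeta)>0$.
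\item[(iii)] If $h>h_\tau$, then $\partial_hZ(\zeta)$ exists and $\partial_hZ(\zeta)<2Z(\zeta)$.
\end{itemize}
Case (i) is clear, and (ii) is Lemma~\ref{lem:left}(b). For (iii), consider the function $h\mapsto u(h-ik\pi)$. On $(h_\tau,h_{-k}]$ it equals $1-e^{2h}$, with derivative $2(\vartheta-1)$. For $h>h_{-k}$ its derivative is $2(u-w)$. The tip of $L_{-k}$ corresponds to an interior point of $E_+$, where $W$ has boundary value $1$ by \eqref{W1}. So the two one-sided derivatives at the tip agree. Since $h>h_\tau\ge h_k$, we have $\zeta\in\Omega$, and
\[
\partial_hZ(\zeta)=2\bigl(u(\zeta)-w(\zeta)\bigr)+2\bigl(\vartheta(h)-1\bigr)=2\bigl(Z(\zeta)-1-w(\zeta)\bigr)<2Z(\zeta)
\]
by Lemma~\ref{lem:left}(c).

\emph{The function $Z$ is nonnegative.} Otherwise it attains a negative minimum at some point of $\C\setminus L_0$. Remove from $\C$ the slits $L_{-k}$, $k\ge0$, and their mirror images. What remains is a connected open set, on which $Z$ is superharmonic by Lemma~\ref{lem:left}(a). The minimum cannot be attained there, since $Z$ would then be a negative constant. By symmetry, it is attained on the mirror image of some $L_{-k}$ with $k\ge1$. This is impossible in each of the cases (i)--(iii).

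\emph{The function $Z$ vanishes.} In the half-plane $\{h>h_0\}$, the function $Z$ is harmonic and nonnegative. By Harnack's inequality, either it vanishes there or $Z(h)\ge C^{-1}h^{-1}$ for large real $h$. On the other hand, \eqref{def:U} gives $|\cU(z)|\le J(G)/y^2$, while (E1) gives $\Re\theta(z)\le y+C$. Hence $Z(h)=O(h^{-2})$, and $Z$ vanishes in the half-plane. The complement of all the slits and their mirror images is connected and dense, and $Z$ is harmonic there. Thus $Z\equiv0$.

If $h_{-k}>h_k$, then (ii) or (iii) occurs at some point, which contradicts $Z\equiv0$. If $h_{-k}<h_k$, then $u(\zeta)=-u(\bar\zeta)$ is harmonic near $h+ik\pi$ for $h_{-k}<h<h_k$, which contradicts Lemma~\ref{lem:left}(a).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sym}}
By Lemma~\ref{lem:reflect}, $\Omega$ is symmetric about the real axis. So $z\maps to\theta^{-1}(\overline{\theta(z)})$ is an anticonformal involution of $\HH$, that is, the reflection in a hyperbolic geodesic. It fixes the unbounded curve $\theta^{-1}((h_0,\infty))$, so the geodesic is a vertical line. Hence $f$ is symmetric about a real point. By (L2), this point is $\ell/2$. Thus $f(z)=\varphi(z(z-\ell))$ with $\varphi$ entire and $\varphi(0)=1$. Lemma~\ref{lem:growth}, applied to $G$, gives $|\varphi(v)|\le e^{\sqrt{|v|}}$.

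The symmetry gives $M=0$, so $c=0$ by Lemma~\ref{lem:signs}. It also gives $E=(-a,0)\cup(\ell,\ell+a)$. The map $v=x(x-\ell)$ carries the measure $|x|\,dx$ on $\R\setminus I$ to the measure $dv$ on $(0,\infty)$, and it carries $E$ onto $(0,a(a+\ell))$. By the second formula in \eqref{def:c}, $J(G)=a(a+\ell)$. This proves the first part of \eqref{profile}. The first formula in \eqref{def:c} now reads
\[
0=\int_0^\infty\Theta'(\varphi^2)\,\varphi^2\,dv=\frac1\tau\int_{v_0}^\infty\varphi^2\,dv-\int_0^\infty\varphi^2\,dv,
\]
which is the second part.\qed

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Let $\tau=1-\Lambda(R)$. Take a minimizer of $J$, and let $\varphi$ and $v_0=\min J$ be given by Proposition~\ref{prop:sym}. The function $\Psi(\bx)=\varphi(|\bx|^2)$ lies in $L^2(\R^2)$, and it extends to $\C^2$ with $|\Psi(\mathbf z)|\le e^{|\mathbf z|}$. So $\Psi\in PW_D$, by (E2). By \eqref{profile}, the fraction of its energy lying in $D(\sqrt{v_0})$ is $1-\tau$. Thus $\Lambda(\sqrt{v_0})\ge\Lambda(R)$, and therefore $v_0\ge R^2$.

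A function $G$ as in the theorem belongs to $\cA$, so
\[
\int_\R\Theta(G)|x|\,dx\ge J(G)\ge v_0\ge R^2 .
\]
If equality holds, then $G$ is a minimizer and $v_0=R^2$. If also $G\le1$, then $I_G=\{0\}$ by (L2). The remaining assertions follow from Lemma~\ref{lem:zeros}, (L2) and Proposition~\ref{prop:sym}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:disk} and \ref{thm:general}]
Put $R=\sqrt{|F|/|S^*|}$ and $\tau=1-\Lambda(R)$. Let $0\ne\Phi\in PW_S$. The function $|\Phi|$ attains its maximum. After translating $\Phi$ and $F$ together and rescaling $\Phi$, we may assume that $\Phi(0)=1=\max|\Phi|$.

Put $\Phi_\alpha(z)=\Phi(ze_\alpha)$ and $G_\alpha(z)=\Phi_\alpha(z)\overline{\Phi_\alpha(\bar z)}$. By Fourier inversion, $G_\alpha$ has type $\omega_S(\alpha)$. For almost every $\alpha$ we have $\int G_\alpha|x|\,dx<\infty$, and Theorem~\ref{thm:line} applies to $G_\alpha(2x/\omega_S(\alpha))$. In polar coordinates,
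\begin{equation}\label{lower}
\int_{\R^2}\Theta(|\Phi|^2)=\int_0^\pi\!\!\int_\R\Theta(G_\alpha)|x|\,dx\,d\alpha\ge R^2\int_0^\pi\frac{4\,d\alpha}{\omega_S(\alpha)^2}=R^2|S^*|=|F| .
\end{equation}
On the other hand, since $|\Phi|\le1$, definition \eqref{def:Theta} gives
\begin{equation}\label{upper}
\int_{\R^2}\Theta(|\Phi|^2)\le|F|+\frac1\tau\int_{\R^2\setminus F}|\Phi|^2-\int_{\R^2}|\Phi|^2 .
\end{equation}
Hence $\int_{\R^2\setminus F}|\Phi|^2\ge\tau\int_{\R^2}|\Phi|^2$. This proves \eqref{bd:main}. By the invariances noted in \S\ref{sec:prelim}, equality holds for the stated pairs of ellipses.

Conversely, suppose that equality holds, and take $\Phi$ to be a maximizer in \eqref{rayleigh}. Then \eqref{lower} and \eqref{upper} are both equalities. The set $\{|\Phi|^2=\tau\}$ is null, so equality in \eqref{upper} gives $F=\{|\Phi|^2>\tau\}$ up to a null set. Equality in \eqref{lower} gives $\{G_\alpha>\tau\}=\{|x|<2R/\omega_S(\alpha)\}$ for almost every $\alpha$. Thus, up to a null set,
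\begin{equation}\label{Fshape}
F=RS^*,\quad\text{centered at the chosen maximum point of }|\Phi| .
\end{equation}
This completes the proof of Theorem~\ref{thm:disk}.

It remains to show that $S$ is an ellipse. By \eqref{Fshape}, every maximizer for the pair $(D(R),D)$ has its largest modulus at the origin. So the difference of two maximizers with the same value at the origin must vanish. Hence the function $\varphi$ in Theorem~\ref{thm:line} is unique, and in particular it does not depend on $\alpha$. Writing $\|xe_\alpha\|=|x|\,\omega_S(\alpha)/2$, we obtain by continuity
\[
|\Phi(\bx)|^2=\varphi(\|\bx\|^2)^2=1+2\varphi'(0)\|\bx\|^2+O(|\bx|^4),\qquad\varphi'(0)<0 .
\]
Since $|\Phi|^2$ is smooth, $\|\bx\|^2$ is a quadratic form. After a linear change of variables, we may assume that $\omega_S\equiv2$ and $F=D(R)$.

Now $G_\alpha(z)=\varphi(z^2)^2$ has only real zeros. So $\Phi_\alpha(z)/\varphi(z^2)$ is entire and zero-free, has order at most $1$, and is unimodular on $\R$. It therefore equals $e^{i\beta(\alpha)z}$ with $\beta(\alpha)$ real. Differentiating at $0$ shows that $\beta(\alpha)=\xi_0\cdot e_\alpha$ for a fixed $\xi_0\in\R^2$. Thus $\Phi(\bx)=e^{i\xi_0\cdot\bx}\Psi(\bx)$, where $\Psi(\bx)=\varphi(|\bx|^2)$.

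By the eigenvalue equation, $\widehat\Psi$ agrees on $D$ with the Fourier transform of $\Lambda(R)^{-1}\mathbf 1_{D(R)}\Psi$, which is a nonzero entire function. So $\widehat\Psi\ne0$ almost everywhere on $D$, and $S$ contains almost every point of $\xi_0+D$. Since $\omega_S\equiv2$, no point of $S$ lies outside the closure of this disk.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:width}]
By Jensen's inequality, $|S^*|\ge4\pi/\bar\omega(S)^2$. So \eqref{bd:main} gives $\lambda_1(T_{F,S})\le\Lambda(\rho)$, with equality for two disks. For nonzero orthogonal projections,
\[
\|P_F+B_S\|=1+\|P_FB_S\|=1+\sqrt{\lambda_1(T_{F,S})}.
\]
Hence the bottom of the spectrum of $(1-P_F)+(1-B_S)$ is $1-\sqrt{\lambda_1(T_{F,S})}$. This gives \eqref{bd:jaming} and its optimality.
\end{proof}

\appendix

\section{A growth estimate}
\begin{lemma}\label{lem:growth}
Let $\ell\ge0$, and let $G\in\cA$ have $I_G=[0,\ell]$. Then
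\[
|G(z)|\le\exp\bigl(2\,|\Im\sqrt{z(z-\ell)}|\bigr)\qquad\text{for all }z\in\C.
\]
\end{lemma}

\begin{proof}
For $\ell=0$, this is (E1). For $\ell>0$, put
\[
V(z)=|\Im\sqrt{z(z-\ell)}|=\Re\sqrt{z(\ell-z)} .
\]
This function is harmonic on $\C\setminus\bigl((-\infty,0]\cup[\ell,\infty)\bigr)$ and vanishes on the two half-lines. Moreover $V(z)-|y|$ is bounded. By (E1), the function $\log|G|-2V$ is subharmonic and bounded above in this domain, and its boundary values are nonpositive. The Phragm\'en--Lindel\"of principle shows that it is nonpositive throughout.
\end{proof}

\section{The comb mapping}
The next lemma is a case of MacLane's theorem \cite{Ma,EY}. We include a proof.

\begin{lemma}\label{lem:comb}
Let $f$, $\theta$ and $L_k$ be as in \S\ref{sec:sym}. Then $\theta(z)\to\infty$ as $z\to\infty$ in $\overline\HH\setminus\{f=0\}$, and $\theta$ maps $\HH$ conformally onto $\Omega=\C\setminus\bigcup_kL_k$.
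\end{lemma}

\begin{proof}
By \eqref{hadamard}, $\Im\theta'(z)=-\sum_ky/|z-z_k|^2<0$ in $\HH$. Since $\HH$ is convex, $\theta$ is injective there. Moreover, $\Im\theta(x+iy)$ is decreasing in $x$.

Let $\sigma=\limsup_{y\to\infty}y^{-1}\log|f(iy)|$ be the exact type of $f$. It is positive, because $f$ is bounded on $\R$ and is not constant. By (E1), the function $\sigma z-i\theta(z)+i\log\|f\|_\infty$ has nonnegative imaginary part in $\HH$. By the choice of $\sigma$, its Herglotz representation has no linear term. Hence
\[
\theta(z)=-i\sigma z+o(|z|)\qquad\text{as }z\to\infty\text{ in the cone }|x|\le y .
\]
By monotonicity in $x$, it follows that $|\Im\theta(z)|\ge\sigma y-o(y)$ for $|x|\ge y$. So $\theta(z)\to\infty$ as $y\to\infty$, uniformly in $x$. If $y$ stays bounded and $|x|\to\infty$, then $\Re\theta(z)\to-\infty$ by (E1). This proves the first assertion.

We also have $\theta\to\infty$ at the zeros of $f$. So the boundary of the open set $\theta(\HH)$ is contained in $\theta(\R\setminus\{f=0\})=\bigcup_kL_k$. Since $\Omega$ is connected and dense, $\Omega\subset\theta(\HH)$. Finally, suppose that $\theta(z)=\theta(x)$ with $z\in\HH$ and $x$ real. Then the values taken by $\theta$ at points of $\HH$ near $x$ would also be taken near $z$, contrary to injectivity.
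\end{proof}

\section{List of notation}
\begin{center}
\small
\begin{tabular}{@{}ll@{}}
\toprule
Symbol & Meaning\\
\midrule
$\Lambda(R)$ & Top eigenvalue for the pair of disks $(D(R),D)$.\\
$\omega_S$, $S^*$ & Width of $S$; polar body of $\frac12(S-S)$.\\
$\tau$, $\Theta$ & Threshold and integrand; see \eqref{def:Theta}.\\
$\cA$, $I_G$, $J$, $M$ & See Definition~\ref{def:class}.\\
$G=f^2$, $I=[0,\ell]$ & A minimizer of $J$, and the interval where it is at least $1$.\\
$E$, $E_\pm$ & The set $\{\tau<G<1\}$, and its positive and negative parts.\\
$\eta$ & The step function $\sgn(x)\Theta'(G(x))$.\\
$b$, $\kappa$, $c$, $\gamma$ & Constants defined in \eqref{hadamard} and \eqref{def:c}.\\
$\cU$, $\cW$, $\cK$ & The Cauchy integrals \eqref{def:U} and \eqref{def:W}, and their difference.\\
$\theta$, $\Omega$, $L_k$, $h_k$ & The map $\log f$, its image, the slits, and their heights.\\
$u$, $w$ & The functions $\frac1\pi\Im\cU$ and $\frac1\pi\Im\cW$, transferred to $\Omega$.\\
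\bottomrule
\end{tabular}
\end{center}

\end{document}
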